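\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title[Transversality of the Torelli locus]{Transversality of the Torelli locus to Newton and Ekedahl--Oort strata in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf ABSTRACT.} We work in an arbitrary characteristic $p>0$. Let $Z$ be a Newton stratum, an Ekedahl--Oort stratum or a central leaf of codimension $c$ in $\cA_g$. We show that if $g\ge c(c+1)(2c+1)$, then the locus of smooth curves with Jacobian in $Z$ is nonempty, generically reduced, and of pure codimension $c$ in $\cM_g$. For $g$ large with respect to $a$, we also show that the curves of $a$-number at least $a$ form an irreducible locus of codimension $a(a+1)/2$. Both results rest on an analogue of the Gieseker--Petri theorem for the Cartier operator.

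\section{Introduction}

Fix a prime $p$ and an algebraically closed field $k$ of characteristic $p$. For $g\ge2$, let $\cM_g$ and $\cA_g$ be the moduli stacks over $k$ of smooth curves of genus $g$ and of principally polarized abelian varieties of dimension $g$. Let $\tau:\cM_g\to\cA_g$ be the Torelli morphism. We call a reduced, locally closed substack $Z$ of $\cA_g$ {\it saturated} if, over every algebraically closed extension of $k$, membership in $Z$ depends only on the isomorphism class of the principally quasi-polarized $p$-divisible group. The strata defined by the $p$-rank, the $a$-number, the Newton polygon and the Ekedahl--Oort type are saturated, and so are the central leaves of \cite[Thm. 3.3]{Oo}. Their dimensions are known. The corresponding problem for curves is long-standing (see the surveys \cite{Pr2} and \cite{Pr4}):

\begin{que}\label{question}
Let $Z$ be one of these strata, of codimension $c$ in $\cA_g$. When is $\tau^{-1}(Z)$ nonempty and of pure codimension $c$ in $\cM_g$?
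\end{que}

Some hypothesis is needed: for $p=2$ there are supersingular curves of every genus, although the codimension of the supersingular locus grows quadratically (see \cite[\S2]{Pr2}). We answer the Question for every $c$, once $g$ exceeds a bound which does not depend on $p$. Put
$$G(c):=c(c+1)(2c+1).$$

\begin{thm}\label{main}
Let $Z\subseteq\cA_g$ be nonempty, saturated, and of pure codimension $c\ge1$. Suppose $g\ge G(c)$. Then $\tau^{-1}(Z)$ is nonempty, generically reduced, and of pure codimension $c$ in $\cM_g$. Moreover, it is dense in $\tau^{-1}(\overline Z)$.
\end{thm}

For the $p$-rank strata, the dimension was computed for all $g$ by Faber and van der Geer \cite[Thm. 2.3]{FG}. In the remark after loc. cit. they ask whether the intersection is transversal; Theorem \ref{main} shows that, in its range, it is so generically. For the finer strata, as far as we know, the dimension was known for all $p$ and large $g$ only in some cases with $c\le4$ (see \cite{Pr1}, \cite{AP}, and \cite{Pr3}). For instance, Pries \cite{Pr3} proved that all Newton polygons of $p$-rank at least $g-4$ occur on $\cM_g$, but the dimensions of the strata of codimensions $5$ and $6$ among them remain undecided there. For $a$-number at least $3$, Dragutinovi\'c \cite{Dr} obtained an upper bound on the dimension.

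For the $a$-number we can say more.

\begin{thm}\label{irred}
Let $a\ge1$ and $m:=a(a+1)/2$. If $g\ge4(m+1)^4$, then the locus of curves of $a$-number at least $a$ is irreducible of codimension $m$ in $\cM_g$.
\end{thm}

\begin{cor}\label{count}
Let $a$, $m$, $g$ be as in Theorem \ref{irred}. As $q$ runs through the powers of $p$, the proportion of smooth curves of genus $g$ over $\mathbb F_q$ which have $a$-number $a$ is $q^{-m}(1+O(q^{-1/2}))$. Here a curve $C$ has weight $1/\#\mathrm{Aut}(C)$.
\end{cor}

This is the leading term predicted by the random Dieudonn\'e module model of Cais, Ellenberg and Zureick-Brown \cite{CEZ}. We prove nothing about their limit $g\to\infty$ with $q$ fixed, and we do not claim that our bounds on $g$ are optimal (see Remark \ref{range}).

The main point is the following (Corollary \ref{petri}): on {\it any} subvariety of small codimension in $\cM_g$, the general curve has no quadratic relation among the differentials killed by a power of the Cartier operator. We prove this by cutting repeatedly with the boundary divisor $\Delta_0$, as in \cite{FG}, while following the limits of a relation on the components of the degenerate curve, as in the proof of the Gieseker--Petri theorem by Eisenbud and Harris \cite{EH}. The limits acquire poles, which we bound in terms of the codimension alone (Proposition \ref{orders} and Lemma \ref{poles}). Moduli of a single exact differential with prescribed zeros and poles are studied by Hippold \cite{Hi}.

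Section 2 defines two invariants of pointed curves and describes their behaviour under degeneration. Theorem \ref{main} is proved in Section 3, and Theorem \ref{irred} and Corollary \ref{count} in Section 4.

\section{Basic invariants of pointed curves}

\subsection{}\label{invariants}
Unless it is called stable, a curve is smooth, projective and connected, over an algebraically closed extension of $k$. In a local coordinate $z$, the Cartier operator on rational differential forms is
\begin{equation}\label{cartier}
\sum_j\alpha_jz^j\,\frac{dz}{z}\longmapsto\sum_j\alpha_{pj}^{1/p}z^j\,\frac{dz}{z}.
\end{equation}
Its kernel consists of the exact forms. We call a form {\it nilpotent} if it is killed by some power of this operator, i.e., if for some $n$ we have $\alpha_j=0$ whenever $p^n\mid j$. In particular, $\alpha_0=0$ for a nilpotent form.

A {\it pointed curve} $(C,S)$ is a curve $C$, of genus $g\ge0$, with a finite ordered set $S$ of closed points. Let $D$ be an effective divisor supported on $S$. Let $N(C,D)$ be the space of nilpotent forms in $H^0(C,\Omega_C(D))$, and let
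$$R(C,D):=\ker\bigl(\Sym^2N(C,D)\to H^0(C,\Omega_C^{\otimes2}(2D))\bigr).$$
Here $\Sym^2$ is the usual quotient of the tensor square. Both spaces commute with extensions of algebraically closed fields. Our invariants are:

\smallskip
$\bullet$ The number of relations $\rho(C,D):=\dim R(C,D)$.

\smallskip
$\bullet$ The {\it defect} $\delta(C,S)$, which is the codimension of the closure of the moduli point of $(C,S)$ in the $k$-stack $\cM_{g,|S|}$.

\smallskip\noindent
The defect does not change if we enlarge the field and add to $S$ a generic point of $C$. We use this to define it when $2g-2+|S|\le0$, and to assume $|S|\ge3$ when convenient. Removing points from $S$ does not increase the defect.

If $C$ has $p$-rank $f$, then $\dim N(C,0)=g-f$. The curves of $p$-rank at most $f$ have codimension $g-f$ (see \cite[Thm. 2.3]{FG}; this is clear for $g\le1$). Thus
\begin{equation}\label{dimN}
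\dim N(C,D)\le\delta(C,S)+\deg D.
\end{equation}

\subsection{Reductions.}\label{reductions}
Let $\kappa$ be an algebraically closed extension of $k$, and let $K$ be the completed algebraic closure of $\kappa((\pi))$. Let $(C,S)$ be a pointed curve over $K$ which is defined over a finite extension of $\kappa((\pi))$ and has $2g-2+|S|>0$. Let $C_v$ run through the normalizations of the irreducible components of its stable reduction. Let $g_v$ be the genus of $C_v$. Let $S_v\subset C_v$ consist of the specializations of points of $S$ and of the branches of the nodes, and put $\delta_v:=\delta(C_v,S_v)$. A node is a {\it loop} if its two branches lie on the same $C_v$.

Each $C_v$ defines a Gauss norm $|\cdot|_v$ on the rational forms on $C$. For $\omega\ne0$, let $\omega_v$ be the reduction to $C_v$ of a multiple of $\omega$ of norm $1$. For a subspace $W$ of $H^0(C,\Omega_C(D))$, let $W_v$ be the reduction of the unit ball of $W$. The space $H^0(C,\Omega_C(D))$ has an orthonormal basis, as it comes from a discretely valued field. By Gaussian elimination so does $W$, and hence $\dim W_v=\dim W$.

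Let $\omega\neq0$ be regular outside $S$. Consider a node with branches $y\in C_v$ and $y'\in C_{v'}$. The stable model has a formal equation $zz'=t$ there, where $z$ reduces to a coordinate at $y$. The points reducing to the node form the annulus $|t|<|z|<1$ (see \cite{BL}). On it we have
\begin{equation}\label{expansion}
\omega=\sum_{j\in\mathbb Z}\alpha_jz^j\,\frac{dz}z,\qquad|\omega|_v=\max_j|\alpha_j|,\qquad|\omega|_{v'}=\max_j|\alpha_jt^j|.
\end{equation}
The expansions of $\omega_v$ at $y$ and of $\omega_{v'}$ at $y'$ are obtained by rescaling and reducing this series, written in $z$ and in $z'=t/z$ respectively. The same holds on the residue discs of smooth points, and (\ref{cartier}) is valid for all these expansions. Therefore $\omega_v$ is regular outside $S_v$, and it is nilpotent (or exact) if $\omega$ is. If $x\in S$ specializes to $\bar x\in C_v$, then $\ord_{\bar x}\omega_v\ge\ord_x\omega$.

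\begin{lem}\label{annulus}
Suppose that $\omega$ is nilpotent.

{\bf (a)} We have $\ord_y\omega_v+\ord_{y'}\omega_{v'}\ge-2$.

{\bf (b)} If $\omega_v$ has a pole at $y$, then $|\omega|_{v'}>|\omega|_v$. In particular, $\omega_v$ is regular at the branches of loops.
\end{lem}

\begin{proof}
Let $i$ be the smallest index at which $|\alpha_j|$ is maximal, and let $i'$ be the largest index at which $|\alpha_jt^j|$ is maximal. The two orders are $i-1$ and $-i'-1$. For $j>i$ we have $|\alpha_jt^j|<|\alpha_it^i|$. Thus $i'\le i$, which gives (a). A pole at $y$ means $i\le0$, and so $i<0$ as $\alpha_0=0$. Then $|\omega|_{v'}\ge|\alpha_it^i|>|\omega|_v$.
\end{proof}

\begin{lem}\label{degeneration}
Let $(C,S)$ have genus $g$ and defect $\delta$, with $2g-2+|S|>0$. Let $X$ be the closure of its moduli point in $\Mbar_{g,|S|}$.

{\bf (a)} Let $Y$ be a prime divisor of $X$ contained in the boundary. There is a pointed curve as in Subsection \ref{reductions} whose moduli point is that of $(C,S)$ and whose reduction is a geometric generic point of $Y$. If the reduction has $e$ nodes and $w$ components, then
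\begin{equation}\label{numerics}
g=\sum_vg_v+e-w+1,\qquad\sum_v\delta_v\le\delta+1-e.
\end{equation}

{\bf (b)} If $g>\delta$, then there is such a $Y$ with $e\ge w$, and hence with $g_v<g$ for all $v$.
\end{lem}

\begin{proof}
Put $n:=|S|$. Take an \'etale chart of $X$, normalize it, and complete it at a point above the generic point of $Y$. After enlarging the residue field we get a stable curve over $\kappa[[\pi]]$, as required. The genus formula is standard. Comparing transcendence degrees over $k$ gives
$$3g-3+n-\delta-1=\dim Y\le\sum_v(3g_v-3+|S_v|-\delta_v)=3g-3+n-e-\sum_v\delta_v.$$
This proves (a). A complete family of $n$-pointed curves of compact type has at most $2g-3+n$ moduli, by the Diaz--Looijenga bound \cite[Lemma 2.4]{FG}. So if $g>\delta$, then $X$ meets the Cartier divisor $\Delta_0$ of curves not of compact type. We take for $Y$ a component of $X\cap\Delta_0$.
\end{proof}

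\begin{prop}\label{orders}
Let $\omega\ne0$ be a nilpotent form on $C$ which is regular outside $S$. Then
$$\sum_{x\in S}\ord_x\omega\le2\delta(C,S)-2.$$
\end{prop}

\begin{proof}
Let $\sigma$ be the left side and $\delta:=\delta(C,S)$. We use induction on $g$. If $g\le\delta$, then $\sigma\le2g-2\le2\delta-2$. Let $g>\delta$ and assume $|S|\ge3$. The existence of a nilpotent form with given lower bounds on its orders depends only on the moduli point. Thus we can replace $(C,S)$ by the curve given by Lemma \ref{degeneration} (b), and apply the inductive hypothesis to each $\omega_v$.

If $w=1$, then all nodes are loops, and Lemma \ref{annulus} (b) gives $\sigma\le2\delta_v-2\le2\delta-2$. If $w\ge2$, then Lemma \ref{annulus} (a) and (\ref{numerics}) give
$$\sigma-2e\le\sum_v(2\delta_v-2)\le2(\delta+1-e)-4.$$
Again $\sigma\le2\delta-2$.
\end{proof}

\begin{lem}\label{poles}
In the situation of Subsection \ref{reductions}, suppose that the reduction has $e\ge1$ nodes. Let $W\ne0$ be a subspace of $N(C,D)$. Let $D_v$ be the smallest effective divisor such that $W_v\subseteq N(C_v,D_v)$. Then $D_v$ contains no branch of a loop, and
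$$\deg D_v\le\deg D+2\Bigl(e-1+\sum_{v'\ne v}\delta_{v'}\Bigr).$$
In particular, if (\ref{numerics}) holds, then $\deg D_v+2\delta_v\le\deg D+2\delta$.
\end{lem}

\begin{proof}
The first claim is Lemma \ref{annulus} (b). Choose $\omega\in W$ such that $\omega_v$ has polar divisor $D_v$. Let $I$ be the set of those $v'$ with $|\omega|_{v'}>|\omega|_v$. By Lemma \ref{annulus} (b), $\omega_v$ can have a pole at a node only if that node joins $v$ to $I$. So $\deg D_v\le\deg D$ if $I$ is empty.

Suppose $I$ is not empty. For $v'\in I$, the form $\omega_{v'}$ is regular at the nodes which join $v'$ to a component outside $I$, again by Lemma \ref{annulus} (b). We can therefore apply Proposition \ref{orders} to $\omega_{v'}$ after removing from $S_{v'}$ the branches of the nodes which lead outside $I\cup\{v\}$.

Let $e_1$ be the number of nodes with both branches on $I$. Let $e_2$ be the number of nodes which join $I$ to $v$, and let $o_1,\dots,o_{e_2}\ge0$ be the orders of the reductions of $\omega$ at their branches on $I$. Let $d$ be the degree of the part of $D$ which specializes to $I$. Summing over $I$ and using Lemma \ref{annulus} (a), we get
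$$-d-2e_1+\sum_io_i\le\sum_{v'\in I}(2\delta_{v'}-2)\le2\sum_{v'\ne v}\delta_{v'}-2.$$
By Lemma \ref{annulus} (a) we also have $\deg D_v\le(\deg D-d)+\sum_i(o_i+2)$. As $e_1+e_2\le e$, the Lemma follows.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{thm}\label{bound}
Let $c\ge1$. Let $(C,S)$ have genus $g$ and defect $\delta$. Let $D$ be an effective divisor supported on $S$ such that $\deg D+2\delta\le2c$. If $\rho:=\rho(C,D)$ is positive, then
$$g+\rho\le c(2c+1)(\delta+1).$$
In particular, $R(C,D)=0$ if $g\ge G(c)$.
\end{thm}

\begin{proof}
Put $b:=c(2c+1)\ge3$. We fix $c$ and use induction on $g$. By (\ref{dimN}) we have $\dim N(C,D)\le2c$, and so $\rho\le b$. This settles the case $g\le\delta$.

Let $g>\delta$. We assume $|S|\ge3$ and replace $(C,S)$ by the curve given by Lemma \ref{degeneration} (b). Let $D_v$ be as in Lemma \ref{poles} for $W:=N(C,D)$, so that $\deg D_v+2\delta_v\le2c$. An orthonormal basis of $W$ for $|\cdot|_v$ defines a lattice in $\Sym^2W$. The reduction of $R(C,D)$ with respect to this lattice is a subspace $R_v$ of $R(C_v,D_v)$ of dimension $\rho$. Thus $\rho_v:=\rho(C_v,D_v)\ge\rho\ge1$ for every $v$.

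Suppose $w\ge2$. Then $\rho+1\le\sum_v\rho_v$. The inductive hypothesis, (\ref{numerics}), and $e\ge w$ give
$$g+\rho\le\sum_v(g_v+\rho_v)+e-w\le b(\delta+1-e+w)+e-w\le b(\delta+1).$$

Suppose $w=1$. Let $S'\subset C_v$ be the specialization of $S$, and put $\delta':=\delta(C_v,S')$. Then $\delta'\le\delta_v\le\delta+1-e$. As all nodes are loops, $D_v$ is supported on $S'$. The inductive hypothesis for $(C_v,S')$ reads
\begin{equation}\label{step}
g-e+\rho_v\le b(\delta'+1).
\end{equation}
If $\delta'<\delta$, then $e\le\delta-\delta'+1\le b(\delta-\delta')$, and we are done.

There remains the case $\delta'=\delta$. Here $e=1$ and $\delta_v=\delta'$. By (\ref{step}), it suffices to show that $R_v\ne R(C_v,D_v)$. Let $y,y'$ be the branches of the node. For $Q=\sum q_{il}\omega_i\omega_l$ in $\Sym^2N(C_v,D_v)$, put
$$B_Q:=\sum q_{il}(\omega_i\otimes\omega_l+\omega_l\otimes\omega_i).$$
This is a rational section of $\Omega\boxtimes\Omega$ on $C_v\times C_v$ which is regular at $(y,y')$. We will check that the linear form $Q\mapsto B_Q(y,y')$ vanishes on $R_v$ but not on $R(C_v,D_v)$.

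Let $(\omega_i)$ be an orthonormal basis of $W$, and let $\sum q_{il}\omega_i\omega_l=0$ be a relation on $C$ with all $|q_{il}|\le1$. Let $\alpha_{i,j}$ be the coefficients of $\omega_i$ in (\ref{expansion}). We have $\alpha_{i,0}=0$. As the node is a loop, we have $|\alpha_{i,j}|\le1$ and $|\alpha_{i,-j}|\le|t|^j$ for $j\ge1$. The coefficient of $(dz/z)^2$ in the relation is
$$\sum_{j\ge1}\sum_{i,l}q_{il}(\alpha_{i,j}\alpha_{l,-j}+\alpha_{l,j}\alpha_{i,-j})=0.$$
We divide by $t$ and reduce; only $j=1$ contributes. The reductions of $\alpha_{i,1}$ and $-\alpha_{i,-1}/t$ are the values of the reduction of $\omega_i$ at $y$ and at $y'$. Thus $B_Q(y,y')=0$ for all $Q\in R_v$.

Let $\kappa_0\subseteq\kappa$ be the algebraic closure of the field of moduli of $(C_v,S')$ over $k$. Then $(C_v,S')$ and $D_v$ descend to $\kappa_0$, and there is a nonzero $Q\in R(C_v,D_v)$ defined over $\kappa_0$. If $B_Q$ were zero, then $p$ would be $2$ and $Q$ would be a linear combination of squares. As $\kappa_0$ is perfect, $Q$ would be the square of a nonzero form, and so not a relation. Thus $B_Q\ne0$. The equality $\delta_v=\delta'$ says that $(y,y')$ has transcendence degree $2$ over $\kappa_0$. Hence $B_Q(y,y')\ne0$, which completes the induction.

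The last assertion follows because $\delta\le c$.
\end{proof}

\begin{cor}\label{petri}
Let $X\subseteq\cM_g$ be irreducible and closed, of codimension at most $c$, where $c\ge1$. If $g\ge G(c)$, then $\Sym^2N(C,0)\to H^0(C,\Omega_C^{\otimes2})$ is injective for all $C$ in a dense open subset of $X$.
\end{cor}

\begin{proof}
Theorem \ref{bound} gives injectivity at the geometric generic point. On a dense open subset of $X$, the spaces $N(C,0)$ form a subbundle of the Hodge bundle, namely the kernel of the linearized $g$-th power of the Cartier operator. Injectivity is an open condition there.
\end{proof}

\subsection{Versal curves.}\label{versal}
We write $\Def(\cdot)$ for the spectrum of the universal deformation ring in characteristic $p$, with polarizations understood. Let $A$ be a principally polarized abelian variety over $k$. Then $A[p^\infty]$ is the orthogonal product of its local-local part $H$ and of an ordinary group. In a deformation of $A[p^\infty]$, the quotient of the connected part by the multiplicative part is a deformation of $H$. This defines a morphism of spectra of power series rings
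$$\gamma:\Def(A)\to\Def(H).$$
By the Serre--Tate theorem, taking the product with the constant ordinary group gives a section of $\gamma$. The quasi-polarized $p$-divisible group at a geometric point $s$ of $\Def(A)$ is the product of the one at $\gamma(s)$ and of an ordinary group. By Grothendieck--Messing theory, the cotangent map of $\gamma$ is the inclusion $\Sym^2\omega_H\subseteq\Sym^2\omega_A$, where $\omega_H$ and $\omega_A$ are the spaces of invariant differentials. In particular, $\gamma$ is formally smooth.

If $A$ is the Jacobian of $C$, then $\omega_A=H^0(C,\Omega_C)$ and $\omega_H=N(C,0)$. The cotangent map of $\tau$ is multiplication of forms (see \cite{OS}). Therefore the composite
$$\beta:\Def(C)\to\Def(H)$$
is formally smooth if and only if $R(C,0)=0$. In this case we call $C$ {\it versal}.

\subsection{Transversality.}\label{transversality}
Let $Z$ be as in Theorem \ref{main}. By the Serre--Tate theorem, $\overline Z$ is also saturated. Let $C\in\tau^{-1}(\overline Z)(k)$ be versal, with Jacobian $A$. Let $Z_H\subseteq\overline Z_H$ be the reduced inverse images of $Z\subseteq\overline Z$ in $\Def(H)$ under the section of $\gamma$. By saturation, the inverse images of $Z$ and $\overline Z$ in $\Def(A)$ are $\gamma^{-1}(Z_H)$ and $\gamma^{-1}(\overline Z_H)$. These equalities hold as schemes, since all terms are reduced. Hence $\overline Z_H$ has pure codimension $c$, and $Z_H$ is dense in it. As $\beta$ is formally smooth, $\tau^{-1}(\overline Z)$ is reduced and of pure codimension $c$ near $C$, and $\tau^{-1}(Z)$ is dense in it near $C$.

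Since $\cA_g$ is smooth, every irreducible component of $\tau^{-1}(\overline Z)$ has codimension at most $c$. By Corollary \ref{petri}, its general $k$-point is versal. This proves all assertions of Theorem \ref{main} except nonemptiness.

\subsection{Nonemptiness.}
By the density just proved, it suffices to show that $\tau^{-1}(\overline Z)$ is nonempty. Let $\ell\ne p$ be a prime. The boundary of the minimal compactification of $\cA_g$ has codimension $g>c$. So a general complete intersection of dimension $c$ in this compactification avoids the boundary and meets $\overline Z$ in a nonempty finite set. Thus the class of $\overline Z$ in $H^{2c}(\cA_g,\mathbb Q_\ell)$ is nonzero. Its pull-back would vanish if $\tau^{-1}(\overline Z)$ were empty, so it is enough to know that $\tau^*$ is injective in degree $2c$.

Both stacks have smooth compactifications over $\mathbb Z$ with relative normal crossings boundary (\cite{DM}, \cite{FC}). So we can check injectivity over $\mathbb C$, where it is classical. In degrees less than $g$, the rational cohomology of $\cA_g$ is generated by the odd Chern characters of the Hodge bundle \cite{Bor}. These pull back to nonzero multiples of the odd $\kappa$-classes \cite{Mu2}. The $\kappa$-classes satisfy no relation in degrees at most $(2g-2)/3$ (\cite{Mi}, with the stable range of \cite{Bol}). As $g\ge G(c)\ge3c+1$, Theorem \ref{main} is proved.\qed

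\begin{exa}
Theorem \ref{main} is false for stable curves, however large $g$ is. The curves with $a$ supersingular elliptic tails have $a$-number at least $a$ and codimension $2a$ in $\Mbar_g$, and $2a<a(a+1)/2$ for $a\ge4$. This is why the induction has to keep track of forms with poles, and not only of the Jacobians of the limit curves.
\end{exa}

\begin{rmk}\label{range}
On the stratum of $p$-rank $g-c$ we have $\dim N(C,0)=c$. Thus the conclusion of Corollary \ref{petri} fails if $c\le g$ and $3g-3<c(c+1)/2$. The best possible bound in that Corollary therefore has order of growth between $c^2$ and $c^3$.
\end{rmk}

\section{Proof of Theorem \ref{irred}}

We fix $a$ and $m$, and put $G:=G(m)$ and $g_1:=(G+1)(m+1)$. Let $T_g\subseteq\Mbar_g$ be the closed locus where the Cartier operator on the sections of the dualizing sheaf has a kernel of dimension at least $a$. Forms in this kernel have no residues. Thus $T_g$ consists of the stable curves whose normalization has $a$-number at least $a$. Let $T_g^\circ:=T_g\cap\cM_g$.

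On $\cA_g$, the $a$-number is the dimension of the intersection of two Lagrangian subbundles of $H^1_{\mathrm{dR}}$, given by the Hodge and the conjugate filtrations (cf. \cite{Ge}). The second is horizontal, and the Kodaira--Spencer map of the first is an isomorphism. So the locus of $a$-number at least $a$ is locally a smooth pull-back of a Schubert variety of codimension $m$ in a Lagrangian Grassmannian. In particular it is normal \cite{RR}. By Theorem \ref{main}, $T_g^\circ$ is nonempty and of pure codimension $m$ for $g\ge G$.

We first show that every component of $T_g^\circ$ comes from genus $g_1$ by adding nodes. Then we show that any two components in genus $g_1$ give rise to the same one in genus $g$.

\subsection{Lagrangians of exact forms.}
We use Raynaud's pairing on exact forms \cite{Ra}, in the way that Mumford \cite{Mu1} used isotropic subspaces for theta characteristics. Let $C$ be a curve over $\kappa$ with points $x_1,\dots,x_n$, where $n\ge1$, and with formal coordinates $z_i$ at $x_i$. For two $n$-tuples of exact Laurent forms, with coefficients $\alpha_{i,j}$ and $\alpha'_{i,j}$ as in (\ref{cartier}), put
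\begin{equation}\label{pairing}
\langle df,\eta\rangle:=\sum_i\Res_{x_i}(f\eta)=\sum_i\sum_{p\nmid j}\frac{\alpha_{i,j}\alpha'_{i,-j}}{j}.
\end{equation}
This pairing is alternating. By the residue theorem, it vanishes on the exact forms on $C$ which are regular outside the $x_i$.

Let $\nu$ be an integer at least twice the genus of $C$. Let $E$ be the symplectic $\kappa$-vector space with basis $z_i^j\,dz_i/z_i$, for $|j|\le\nu$ and $p\nmid j$. For an effective divisor $D$ supported on the $x_i$, let $E(D)\subseteq E$ be the subspace where the poles are bounded by $D$.

Consider the exact forms on $C$ with poles only at the $x_i$, of order at most $\nu+1$. Truncation maps them injectively onto an isotropic subspace $\Lambda_C$ of $E$. The sheaf of locally exact forms is the cokernel of Frobenius on the structure sheaf, so it has Euler characteristic $0$. Hence $\dim\Lambda_C\ge\frac12\dim E$, and $\Lambda_C$ is Lagrangian.

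Let $\Spec\kappa[[u]]$, where $u=(u_1,\dots,u_d)$, be the base of a formally versal deformation of $C$, of the points $x_i$, and of the coordinates $z_i$ modulo $z_i^{2\nu+2}$. The above applies to each geometric fibre. By Grauert's theorem the resulting spaces form a Lagrangian subbundle $\Lambda_u$ of $E\otimes\kappa[[u]]$, whose formation commutes with base change.

\begin{lem}\label{schubert}
Suppose $R(C,D)=0$. Let $\Lambda$ be a Lagrangian subspace of $E$ contained in $E(D)$. Then the locus where $\dim(\Lambda_u\cap\Lambda)\ge a$ has dimension at most $d-m$.
\end{lem}

\begin{proof}
Let $V:=\Lambda_C\cap\Lambda$, viewed as a subspace of $N(C,D)$. Choose a Lagrangian complement to both $\Lambda$ and $\Lambda_C$. Then $\Lambda_u$ is the graph of a symmetric bilinear form on $\Lambda$, whose radical at $u=0$ is $V$. Splitting off a nondegenerate summand, we get a symmetric form $\Sigma(u)$ on $V$ with $\Sigma(0)=0$. Our locus is where $\Sigma(u)$ has corank at least $a$.

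A tuple $\xi$ of vector fields in $\kappa((z_i))\,\partial/\partial z_i$ defines a first order deformation, by regluing the formal discs to the affine curve $C\setminus\{x_1,\dots,x_n\}$ (cf. \cite{ACKP}). An extension of $\omega\in V$ to this deformation has expansion $\omega+\varepsilon(d\iota_\xi\omega+\omega')$, where $\omega'$ is an exact form on the affine curve. Thus, up to sign, the derivative of $\Sigma$ along $\xi$ is
$$(\omega,\eta)\longmapsto\langle d\iota_\xi\omega,\eta\rangle=\sum_i\Res_{x_i}(\xi\,\omega\,\eta).$$
An element of $\Sym^2V$ annihilated by all these forms lies in $R(C,D)$, and so it is zero. Hence $\Sigma$ is a formally smooth map to the space of symmetric forms on $V$. In that space, the forms of corank at least $a$, if there are any, have codimension $m$.
\end{proof}

\subsection{Degenerations of the components.}

\begin{prop}\label{noreducible}
Let $X$ be the closure in $\Mbar_g$ of an irreducible component of $T_g^\circ$. Let $Y$ be a prime divisor of $X$ whose geometric generic curve $C_0$ has a singular irreducible component $\Gamma$ of geometric genus at least $G$. Then $C_0=\Gamma$.
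\end{prop}

\begin{proof}
By Lemma \ref{degeneration} (a) and its proof, we can take $C_0$ to be the special fibre of a stable curve over $O:=\kappa[[\pi]]$ whose generic fibre lies above the generic point of $X$. The relations (\ref{numerics}) hold with $\delta\le m$. Let $C_v$ be the normalization of $\Gamma$, and let $r\ge1$ be the number of nodes of $\Gamma$. Suppose that the union $\Gamma'$ of the other components is nonempty. Let $x_1,\dots,x_n$ be the points where it meets $\Gamma$. We will vary $\Gamma$ while keeping the rest of the curve fixed.

\smallskip
{\it Step 1: a family of curves.} Put $\nu:=2g+2m$. Let $\kappa[[u,s]]$ be the universal deformation ring of $\Gamma$, of the $x_i$, and of coordinates $z_i$ modulo $z_i^{2\nu+2}$. Here $s=(s_1,\dots,s_r)$ are smoothing parameters for the nodes of $\Gamma$, and $u=(u_1,\dots,u_d)$. We lift the $z_i$ to formal coordinates on the universal curve. Over $s=0$, the normalization of this curve is a formally versal deformation of $C_v$ as in Lemma \ref{schubert}.

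Deformations of the pointed curves $\Gamma$ and $\Gamma'$, with formal coordinates $z_i$ and $z_i'$, can be sewn by the equations $z_iz_i'=t_i$. For any choice of coordinates, sewing the universal deformations, with indeterminates $t_i$, gives the universal deformation of $C_0$. Hence there are a deformation $\Gamma'_O$ of $\Gamma'$ over $O$, with coordinates, and nonzero $t_i\in\pi O$ with the following property. The sewn curve over $P:=\Spec O[[u,s]]$ restricts to our given curve along a section $\Spec O\to P$.

Let $P_T$ be an irreducible component of the inverse image of $T_g$ in $P$ which contains this section. Its generic point maps to a point of $T_g^\circ$ which specializes to the generic point of $X$. So it maps to that generic point. Where the curve is smooth, $T_g$ is the inverse image of a locus of codimension $m$ in the smooth stack $\cA_g$. Thus $P_T$ has codimension at most $m$ in $P$.

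Let $F$ be an irreducible component of $P_T\cap\{\pi=0\}$. Its generic point maps to a boundary point of $X$ which specializes to the generic point of the divisor $Y$, and hence to that generic point. So no node of $C_0$ is smoothed over $F$. We conclude that
\begin{equation}\label{toolarge}
F\subseteq\Spec\kappa[[u]],\qquad\dim F\ge d+r-m>d-m.
\end{equation}

\smallskip
{\it Step 2: limits of exact forms.} Choose a discrete valuation ring of the function field of $P_T$ which dominates the local ring at the generic point of $F$. Complete it, with a coefficient field containing $\kappa$. We obtain a curve $C_1$ of $a$-number at least $a$ over the completed algebraic closure $K_1$ of $\kappa_1((\pi))$, where $\kappa_1$ is an algebraically closed extension of the function field of $F$.

Let $W$ be an $a$-dimensional space of exact holomorphic forms on $C_1$. Let $W_v$ be its reduction to the fibre over $\kappa_1$ of the deformation of $C_v$. The reduction of $C_1$ has as many nodes as $C_0$, and its other components are those of $\Gamma'$. By Lemma \ref{poles} and (\ref{numerics}), the poles of $W_v$ are bounded by an effective divisor $D=\sum d_ix_i$ with $\deg D+2\delta_v\le2m$. Theorem \ref{bound}, applied to $C_v$ over $\kappa$, gives $R(C_v,D)=0$.

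\smallskip
{\it Step 3: isotropy.} Let $\Lambda_0\subseteq E(D)$ be the smallest $\kappa$-subspace such that $\Lambda_0\otimes\kappa_1$ contains the image of $W_v$. We claim that $\Lambda_0$ is isotropic.

Let $\kappa_2$ be an algebraic closure of the fraction field of the domain $\kappa_1\otimes_\kappa\kappa_1$, and let $K_2$ be the completed algebraic closure of $\kappa_2((\pi))$. The two embeddings of $\kappa_1$ in $\kappa_2$ extend to embeddings $j_1,j_2:K_1\to K_2$ over $O$. By the sewing construction, the points of $j_1C_1$ and of $j_2C_1$ which reduce to $\Gamma'$ form the same analytic space $U$. It is the generic fibre of $\Gamma'_O$ with the closed discs $|z_i'|\le|t_i|$ removed. Its ends are the annuli with coordinates $z_i=t_i/z_i'$.

Let $\omega,\eta\in W$ have norm $1$ at $v$. Then $j_1\omega$ and $j_2\eta$ are holomorphic, locally exact forms on $U$. Write $j_1\omega=df$ locally. The image of $f\cdot j_2\eta$ under the Cartier operator does not change if we add a $p$-th power to $f$. So these images glue to a holomorphic form on $U$. Its residues along the ends of $U$ add up to zero. Indeed, this is true for the rational forms whose poles are at the centres of the removed discs, and such forms are dense. By (\ref{cartier}), this says that the convergent sum (\ref{pairing}), formed with the expansions of $j_1\omega$ and $j_2\eta$ on the annuli, is zero. Reducing it, we get $\langle j_1\omega_v,j_2\eta_v\rangle=0$. As the poles have order at most $2m\le\nu$, this pairing can be computed in $E\otimes\kappa_2$. The fields $j_1\kappa_1$ and $j_2\kappa_1$ are linearly disjoint over $\kappa$, and the claim follows.

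\smallskip
The subspace $E(D)$ contains its orthogonal complement, so $\Lambda_0+E(D)^\perp$ is isotropic. Let $\Lambda$ be a Lagrangian subspace containing it. Then $\Lambda\subseteq E(D)$, and we have $\dim(\Lambda_u\cap\Lambda)\ge a$ at the generic point of $F$. Lemma \ref{schubert} now contradicts (\ref{toolarge}).
\end{proof}

\begin{lem}\label{loop}
Let $(C,S)$ have defect $\delta$ and genus $g\ge(G+1)(\delta+1)$. Then its moduli point specializes to a stable curve which has a singular irreducible component of geometric genus at least $G$.
\end{lem}

\begin{proof}
We use induction on $g$ and apply Lemma \ref{degeneration} (b). If $w=1$, the reduction has geometric genus $g-e\ge g-\delta-1\ge G$. Let $w\ge2$. If we had $g_v<(G+1)(\delta_v+1)$ for all $v$, then (\ref{numerics}) and $e\ge w$ would give
$$g\le(G+1)(\delta+1-e+w)-w+(e-w+1)<(G+1)(\delta+1).$$
So the inductive hypothesis applies to some $(C_v,S_v)$. By properness, a specialization of $(C_v,S_v)$ extends to a specialization of the whole stable curve.
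\end{proof}

\begin{cor}\label{descent}
Let $g>g_1$, and let $X$ be the closure of an irreducible component of $T_g^\circ$. There is an irreducible component $X'$ of $T_{g_1}^\circ$ such that $X$ contains all stable curves obtained from a curve in $X'$ by identifying $g-g_1$ pairs of points.
\end{cor}

\begin{proof}
By Lemma \ref{loop}, some stable curve in $X$ has a loop on a component of geometric genus at least $G$. Near this curve, the loop persists along a divisor of $X$; let $Y$ be the closure of one of its components. Proposition \ref{noreducible} applies to $Y$. So its generic curve is irreducible, with $e\ge1$ nodes and geometric genus $g-e\ge G$.

The normalization, pointed by the $2e$ branches, has defect at most $m+1-e$ by (\ref{numerics}). It lies in $T^\circ_{g-e}$, which has pure codimension $m$. Hence $e=1$, the normalization is the generic curve of a component of $T^\circ_{g-1}$, and the two branches are independent generic points. Thus $X$ contains every curve obtained by identifying two smooth points on a stable curve in the closure of that component. We repeat this until we reach genus $g_1$.
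\end{proof}

\subsection{Versal stable curves.}\label{stableversal}
Let $C$ be a stable curve over $k$. The Raynaud extension of the generalized Jacobian over $\Def(C)$ is an extension of a principally polarized abelian scheme $B$ by a torus (see \cite[Ch. II]{FC}). The $a$-numbers of the curve and of $B$ agree at every point. On a subscheme where certain nodes persist, and where the partial normalization at these nodes is of compact type, $B$ is the Jacobian of that partial normalization.

Let $H$ be the local-local part of the $p$-divisible group of the closed fibre of $B$. As in Subsection \ref{versal}, we get $\beta:\Def(C)\to\Def(H)$, and we call $C$ {\it versal} if $\beta$ is formally smooth. By the normality noted at the beginning of this section, the locus of $a$-number at least $a$ in $\Def(H)$ is irreducible if it is nonempty. Therefore:

\smallskip
$(*)$ {\it A versal stable curve in $T_g$ lies on only one irreducible component of $T_g$.}

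\begin{lem}\label{examples}
A stable curve $C$ is versal in each of the following cases.

{\bf (a)} Its normalization consists of one versal curve and of ordinary curves (possibly rational).

{\bf (b)} It is obtained by gluing two versal curves $C'$ and $C''$ at $r$ general pairs of points, where $r\ge\dim N(C',0)\cdot\dim N(C'',0)$.
\end{lem}

\begin{proof}
In case (a), the deformations which preserve all nodes already map onto the tangent space of $\Def(H)$.

In case (b), this tangent space consists of the symmetric forms on $N(C',0)\oplus N(C'',0)$. The deformations which preserve all nodes give the two diagonal blocks. Now smooth only the node with branches $y\in C'$ and $y'\in C''$, by $zz'=t$. Then $B$ is the Jacobian of a smoothing of the curve of compact type obtained by gluing $y$ to $y'$. Extend $\omega\in N(C',0)$ and $\eta\in N(C'',0)$ by zero to this curve, and then to its smoothing. Near the node we have $\omega=zf\,dz/z$ and $\eta=z'f'\,dz'/z'$, and hence $\omega\eta=-tff'(dz/z)^2$. So the Kodaira--Spencer class of $\partial/\partial t$ takes the value $\pm\omega(y)\eta(y')$ on $\omega\otimes\eta$ (this is Fay's formula, cf. \cite[Ch. III]{Fa}). For $r$ general pairs $(y,y')$, these bilinear forms span the off-diagonal block.
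\end{proof}

\subsection{End of the proof of Theorem \ref{irred}.}
Let $g\ge4(m+1)^4$. Then $g\ge2g_1+m^2$. Let $X'$ be an irreducible component of $T_{g_1}^\circ$. By Corollary \ref{petri} and (\ref{dimN}), it has a dense open subset $U'$ of versal curves $C'$ with $\dim N(C',0)\le m$. Let $\mathcal S(X')$ be the set of stable curves of genus $g$ over $k$ whose normalization consists of one curve in $U'$ and of ordinary curves. They lie in $T_g$, and they are versal by Lemma \ref{examples} (a).

We check that they all lie on the same component of $T_g$. The irreducible members of $\mathcal S(X')$ form an irreducible family. By $(*)$, this family lies on a unique component of $T_g$, which we denote by $[X']$. Next, consider a member all of whose ordinary components are rational. It is a limit of irreducible members, as we see by smoothing the nodes in a spanning tree of its dual graph while keeping the curve in $U'$ fixed. So it lies on $[X']$. Finally, take any member, fix its dual graph and its component in $U'$, and let the other pointed components vary freely. This gives an irreducible family in $T_g$ whose closure contains a member of the previous kind. By $(*)$, this family lies on $[X']$. Thus $\mathcal S(X')\subseteq[X']$.

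Let $X''$ be a second component of $T_{g_1}^\circ$, with open subset $U''$. Glue $C'\in U'$ to $C''\in U''$ at $g-2g_1+1>m^2$ general pairs of points. The resulting curve has genus $g$, and it is versal by Lemma \ref{examples} (b). By deforming $C''$ to an ordinary curve, we see that it lies on $[X']$. By symmetry it lies on $[X'']$. From $(*)$ we get $[X']=[X'']$.

The closure $X$ of an irreducible component of $T_g^\circ$ is an irreducible component of $T_g$. By Corollary \ref{descent} it meets some $\mathcal S(X')$, and so $X=[X']$ by $(*)$. As $[X']$ does not depend on $X'$, the locus $T_g^\circ$ is irreducible.\qed

\subsection{Proof of Corollary \ref{count}.}
The locus $T_g^\circ$ is defined over $\mathbb F_p$, and it is geometrically irreducible of dimension $3g-3-m$. By the density statement of Theorem \ref{main}, the curves of $a$-number exactly $a$ form a dense open subset of it. Weighted counts of curves are numbers of $\mathbb F_q$-points on the coarse moduli space. So the Corollary follows from the Lang--Weil estimate for this subset and for $\cM_g$.\qed

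\end{document}
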